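\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Ex}{\mathbb E}

\begin{document}
\title{Intervals in the projections of self-affine sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setlength{\parskip}{0.3cm} \setlength{\parindent}{0cm}

\begin{abstract}
Let $E$ be a plane self-affine set with strongly irreducible and proximal linear parts, carrying a Bernoulli measure of dimension greater than $1$. Let $\chi_1<\chi_2$ be the Lyapunov exponents, let $\mu_F$ be the Furstenberg measure and put $\tau=(\chi_2/\chi_1-1)\dim_H\mu_F$. We prove that if $\tau>1$ then every orthogonal projection of $E$ contains an interval, and that otherwise this holds outside a set of directions of dimension at most $1-\tau<1$. The pieces of $E$ may overlap and no parameter is chosen at random. For separated systems of positive matrices we also give a condition, sharp up to the endpoint, for the projections of a Bernoulli measure to have H\"older continuous densities.
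\end{abstract}

\section{Introduction}

If a Borel set $E\subset\R^2$ has Hausdorff dimension $\dim_HE>1$, then by Marstrand's theorem \cite{Mar} its projection $\pi_\theta E$ has positive length for almost every direction $\theta$. In general one can neither replace `almost every' by `every' nor `positive length' by `non-empty interior'. There are even sets of full area none of whose projections contains an interval, see \cite{Mat}. Both improvements are expected for sets with enough recursive structure, but proofs of the existence of intervals that work as soon as the dimension exceeds $1$ have relied on a supply of independent random choices. These may be built into the set, as for fractal percolation \cite{PR,RS}, or introduced by perturbing it, as in the theorem of Moreira and Yoccoz on sums of Cantor sets \cite{MY}.

For a given self-affine set, the \emph{dimension} of the projections is now well understood. Falconer and Kempton \cite{FK} showed that many systems of positive matrices have at most one exceptional direction. After the work of B\'ar\'any, Hochman and Rapaport \cite{BHR,HR}, B\'ar\'any, K\"aenm\"aki and Kolossv\'ary \cite{BKK} proved that $\dim_H\pi_\theta E=\min\{\dim_HE,1\}$ for all $\theta$ whenever the matrices are strongly irreducible. Concerning \emph{length}, Algom, Rodriguez Hertz and Wang \cite{ARW} showed that all projections of a strongly irreducible and proximal self-affine measure are absolutely continuous if its correlation dimension and the Frostman exponent of its Furstenberg measure add up to more than $2$. See \cite{JS} for self-similar sets, and \cite{Bar} for the connection between bounded densities and Hausdorff measure. Absolute continuity says nothing about an individual line, and so does not produce intervals.

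This paper is about \emph{intervals}. We attach to a Bernoulli measure on $E$ a number $\tau>0$ that depends only on the matrices and the probabilities. When the measure has dimension greater than $1$, we show that the directions in which $\pi_\theta E$ has empty interior have dimension at most $1-\tau$ if $\tau\le1$, and that there are no such directions if $\tau>1$. Two consequences are easily stated.
\begin{itemize}
\item Every strongly irreducible and proximal self-affine set of dimension greater than $1$ has intervals in almost all of its projections.
\item Let the matrices $A_i$ be positive with no common eigenvector, and let their transposes map the positive quadrant onto non-overlapping cones. If $\sum_iA_i$ has spectral radius greater than $1$, then every projection of $E$ contains an interval, for every choice of translations for which $E$ is not a single point. If the spectral radius is less than $1$, no projection does.
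\end{itemize}
The condition $\tau>1$ requires the maps to be markedly non-conformal. We do not know whether exceptional directions can really occur when $\tau\leq1$.

The proof estimates each Littlewood--Paley piece of a projected measure at each point, that is, on each line. If such a piece is large on some line, then there is almost no cancellation when we expand it repeatedly by self-affinity. We show that the absence of cancellation at a step fixes the slope of the pulled-back line very accurately, while the slope in turn restricts the last map that was applied. Thus few sequences of maps avoid cancellation, whereas every bad line needs many of them. Comparing an oscillatory sum with a slowly varying majorant is an idea of Dolgopyat \cite{Dol}, and the counting is in the spirit of the Erd\H os--Kahane argument for Bernoulli convolutions, see \cite{PSS}.

\section{Preliminaries}

Let $\Lambda=\{1,\dots,k\}$ and let $T_i(x)=A_ix+d_i$ $(i\in\Lambda)$ be an iterated function system (IFS) of invertible affine maps of $\R^2$ with $\|A_i\|<1$. Its attractor is the self-affine set $E$. After rescaling, $T_i(D)\subset D$, where $D$ is the closed unit disc. The IFS is \emph{strongly separated} if the sets $T_i(E)$ are disjoint. For a word $w=i_1\cdots i_n$ we write $T_w=T_{i_1}\circ\cdots\circ T_{i_n}$, $A_w=A_{i_1}\cdots A_{i_n}$ and $x_w=T_w(0)$. A \emph{subsystem} is an IFS made up of finitely many maps $T_w$. Its attractor is a subset of $E$.

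Probabilities $p_i>0$ determine a \emph{Bernoulli measure} $\mu=\sum_ip_iT_i\mu$ on $E$. We put $p_w=p_{i_1}\cdots p_{i_n}$ and $H(p)=-\sum_ip_i\log p_i$. For $0<\delta<1$, let $W_\delta$ consist of the words $w$ with $\|A_w\|\le\delta$ that have no proper prefix with this property. For these words $\|A_w\|$ is comparable to $\delta$, and
\begin{equation}\label{cut}
\mu=\sum_{w\in W_\delta}p_wT_w\mu=\sum_{w\in\Lambda^n}p_wT_w\mu .
\end{equation}
The singular values of a matrix are $\alpha_1\geq\alpha_2$. The \emph{Lyapunov exponents} $0<\chi_1\le\chi_2$ are the almost sure limits of $-\frac1n\log\alpha_j(A_{i_1\cdots i_n})$, $j=1,2$. The dimension of a measure is $\dim_H\nu=\inf\{\dim_HU:\nu(U)>0\}$, which is the essential infimum of its lower local dimension.

A \emph{direction} $\theta$ is a line through the origin, the distance between directions is their angle, and $\pi_\theta$ is orthogonal projection \emph{onto} $\theta$. Let $\phi_w(\theta)=A_w^T\theta$. Since $\langle v,T_wx\rangle=\langle A_w^Tv,x\rangle+\langle v,x_w\rangle$, for any set $U$
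\begin{equation}\label{copy}
\pi_\theta(T_wU)\ \text{ is similar to }\ \pi_{\phi_w(\theta)}U.
\end{equation}

We say that the IFS is \emph{SIP} (strongly irreducible and proximal) if no non-empty finite set of directions is preserved by all the $A_i$, and some $A_w$ has eigenvalues of different moduli. In this case $\chi_1<\chi_2$, and there is a unique probability measure with $\mu_F=\sum_ip_i\phi_i\mu_F$, the \emph{Furstenberg measure}. It has positive dimension, and in particular no atoms, see \cite{BL}. We define
\[
\tau(\mu)=\frac{\chi_2-\chi_1}{\chi_1}\,\dim_H\mu_F>0 .
\]

The IFS is \emph{exponentially separated} if there is $b>0$ such that $\sup_D|T_w-T_{w'}|\ge b^n$ for all $n$ and all distinct $w,w'\in\Lambda^n$. Strong separation implies this, see \cite{BHR}. We will use the following known results.

\begin{theorem}[{\cite[Theorem 1.3]{BHR}, \cite[Theorem 1.1]{HR}}]\label{known}
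Suppose that the IFS is SIP and exponentially separated, and that $E$ is not a single point. If $H(p)>\chi_1$, then $\dim_H\mu>1$, and $\dim_H\pi_\theta\mu=1$ for $\mu_F$-almost every $\theta$.
\end{theorem}

\begin{theorem}[\cite{HSo}]\label{HSo}
Suppose that the IFS is SIP, that the $A_i$ have algebraic entries and positive determinants, and that $A_w$ and $A_{w'}$ are not proportional for $w\neq w'$. Then $\dim_H\mu_F=\min\{1,H(p)/(\chi_2-\chi_1)\}$.
\end{theorem}

We call an IFS \emph{positive} if, for each $i$, either $A_i$ or $-A_i$ has strictly positive entries. Let $\Q=\{v\in\R^2:v_1v_2\ge0\}$, which we also regard as a closed arc of directions. For a positive IFS it is standard that the arcs $\phi_w(\Q)\subset\Q$ shrink exponentially with the length of $w$, and that for some $c_0>0$ and all words $w$
\begin{equation}\label{pos}
|A_w^Tv|\ge c_0\|A_w\|\,|v|\qquad(v\in\Q).
\end{equation}
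The only periodic directions of a positive matrix are its two eigendirections, so a positive IFS with no common eigenvector is SIP. We say that a positive IFS has \emph{non-overlapping cones} if the arcs $\phi_i(\Q)$ have disjoint interiors. The same then holds for the arcs $\phi_w(\Q)$, $w\in\Lambda^n$, for each $n$. This is a slight weakening of a hypothesis of Hueter and Lalley \cite{HL}.

\section{Statement of Results}

Let $X(E)$ be the set of directions $\theta$ for which $\pi_\theta E$ contains no interval. Our main theorem makes no separation assumption.

\begin{theorem}\label{main}
Let $E$ be the attractor of a plane SIP system and let $\mu$ be a Bernoulli measure on $E$ with $\dim_H\mu>1$.
\begin{itemize}
\item[(i)] If $\tau(\mu)>1$, then $\pi_\theta E$ contains an interval for every $\theta$.
\item[(ii)] If $\tau(\mu)\le1$, then $\dim_HX(E)\le1-\tau(\mu)$.
\end{itemize}
\end{theorem}

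The intervals come from measures whose projections have continuous densities. For separated positive systems we can say almost exactly which Bernoulli measures have this property.

\begin{theorem}\label{meas}
Let $\mu$ be a Bernoulli measure for a strongly separated positive IFS with non-overlapping cones. Suppose that there are $s>1$ and $C$ such that $p_w\le C\|A_w\|^s$ for all words $w$. Then for every unit vector $v\in\Q$ the image of $\mu$ under $x\mapsto\langle v,x\rangle$ has a density $f(v,\cdot)$, and $f(v,t)$ is H\"older continuous in $(v,t)$.
\end{theorem}

Conversely, if even one projection of $\mu$ has a bounded density then $p_w\le C\|A_w\|$ for all $w$, because $T_w(D)$ has measure at least $p_w$ and diameter $2\|A_w\|$.

We now give some consequences of Theorem \ref{main}. The first adds interior points to Marstrand's theorem.

\begin{cor}\label{ae}
If $E$ is the attractor of a plane SIP system and $\dim_HE>1$, then $\dim_HX(E)<1$. In particular, almost every projection of $E$ contains an interval.
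\end{cor}

\begin{proof}
Choose $1<s<\dim_HE$. For small $\delta$ there are at least $\delta^{-s}$ points of $E$ that are $5\delta$-separated, and hence this many words $w\in W_\delta$ with the $T_w(E)$ disjoint. We apply Lemma \ref{positive} of the appendix, keeping only those $w$ that use the most frequent pair $(y,y')$. In suitable coordinates this gives a strongly separated positive SIP subsystem of at least $\delta^{-s}/C$ maps, whose matrices satisfy $|A^Tv|\ge\delta|v|/C$ on $\Q$, with $C$ independent of $\delta$. With equal probabilities and $\delta$ small we have $H(p)>\chi_1$. By Theorem \ref{known}, Theorem \ref{main} applies to this subsystem.
\end{proof}

In the next two corollaries the translations are arbitrary, provided that the $T_i$ have no common fixed point.

\begin{cor}\label{cones}
Let the $A_i$ have strictly positive entries, non-overlapping cones and no common eigenvector, and suppose that $E$ is not a single point. Let $\rho$ be the spectral radius of $A_1+\cdots+A_k$. If $\rho>1$ then every projection of $E$ contains an interval. If $\rho<1$ then every projection has length zero.
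\end{cor}

\begin{proof}
The norm of a positive matrix is comparable to the sum of its entries, so $Z_n=\sum_{w\in\Lambda^n}\|A_w\|$ is comparable to $\rho^n$. Covering $E$ by the sets $T_w(D)$ settles the case $\rho<1$.

If $\rho>1$, give the SIP subsystem $\{T_w:w\in\Lambda^n\}$ the probabilities $\|A_w\|/Z_n$. By \eqref{pos}, $H(p)-\chi_1\ge\log(c_0Z_n)$, which is positive for large $n$. The arcs $\phi_w(\Q)$ of a given generation do not overlap and have lengths bounded below exponentially, so the system is exponentially separated, and $\dim_H\mu>1$ by Theorem \ref{known}. The maps $\phi_w$ form a strongly separated conformal IFS on a compact arc in the interior of $\Q$, with derivatives comparable to $\alpha_2(A_w)/\alpha_1(A_w)$. The usual formula for such systems gives $\dim_H\mu_F=H(p)/(\chi_2-\chi_1)$. Hence $\tau(\mu)=H(p)/\chi_1>1$.
\end{proof}

\begin{cor}\label{alg}
Let the matrices be as in Theorem \ref{HSo} and suppose that $E$ is not a single point. If there are probabilities with $H(p)>\chi_1$ and $\chi_2>2\chi_1$, then every projection of $E$ contains an interval.
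\end{cor}

\begin{proof}
Distinct products of matrices with algebraic entries are exponentially separated, see \cite{HSo}, so $\dim_H\mu>1$ by Theorem \ref{known}. By Theorem \ref{HSo}, $\tau(\mu)=\min\{H(p),\chi_2-\chi_1\}/\chi_1>1$.
\end{proof}

The intervals survive when lines are replaced by curves. We prove the following at the end of Section 4.

\begin{cor}\label{curves}
In the situation of Theorem \ref{main}(i) there are $x_0\in E$ and a non-zero vector $v_0$ such that $\Phi(E)$ contains an interval whenever $\Phi:\R^2\to\R$ is $C^1$ and $\langle\nabla\Phi(x_0),v_0\rangle\ne0$. In particular, the distance set $\{|x-y|:x\in E\}$ contains an interval for every $y$ outside one line.
\end{cor}

\subsection{Examples}

Let $0<r<(3-\sqrt5)/2=0.38\ldots$, let
\[
A_1=r\begin{pmatrix}2&1\\1&1\end{pmatrix},\qquad A_2=r\begin{pmatrix}1&1\\1&2\end{pmatrix},
\]
and take any translations for which $T_1$ and $T_2$ have different fixed points. Corollary \ref{cones} applies with $\rho=5r$. So all projections of $E$ have length zero when $r<1/5$, and all contain intervals when $r>1/5$. As $r$ decreases to $1/5$ the dimension of $E$ tends to $1$, while every Furstenberg measure lies on a fixed Cantor set of dimension less than $1$. For $r$ near $1/5$ these sets therefore fall outside the absolute continuity criterion of \cite{ARW}.

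If the arcs $\phi_i(\Q)$ are disjoint, the hypotheses of Corollary \ref{cones} are stable under small changes of the $T_i$. Thus there are open sets of systems, with dimension as close to $1$ as we please, all of whose projections contain intervals.

\section{Proof of the Main Theorem}

Most of the work concerns a positive IFS with a Bernoulli measure $\mu$ that satisfies four conditions, on strips, balls, cones and eccentricity. For some $0\le\beta\le1$, $0<\eta\le1$, $0<\tau\le2$, $\kappa\ge1$ and $C$, we require
\begin{align}
\mu\{x:|\langle v,x\rangle-t|\le\delta\}&\le C\delta^\beta,\tag{S}\\
\mu(B(x,\delta))&\le C\delta^{\beta+\eta},\tag{B}\\
\sum\{p_w:w\in W_\delta,\ \theta\in\phi_w(\Q)\}&\le C\delta^\tau,\tag{C}\\
\|A_w\|^\kappa&\le C\alpha_2(A_w),\tag{E}
\end{align}
for all $0<\delta<1$, unit vectors $v\in\Q$, $t\in\R$, $x\in\R^2$, directions $\theta$ and words $w$. The next proposition reduces Theorem \ref{main} to this setting. Its proof uses familiar methods and is given in the appendix.

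\begin{prop}\label{sub}
Under the hypotheses of Theorem \ref{main}, let $1<s<\dim_H\mu$ and $\tau_0=\min\{\tau(\mu),s\}$. There are $\eta$, $\kappa$ and a linear change of coordinates such that, for every small $\varepsilon>0$, some positive subsystem has a Bernoulli measure satisfying {\rm(S), (B), (C)} and {\rm(E)} with $\beta=1-\varepsilon$ and $\tau=\tau_0-\varepsilon$.
\end{prop}

We describe lines by affine functions $\ell:\R^2\to\R$. These form a three-dimensional space with norm $\|\ell\|=\sup_D|\ell|=|\ell(0)|+|\nabla\ell|$. We write $\ell T_w$ for $\ell\circ T_w$, so that $\|\ell T_w\|\le\|\ell\|$ and $\nabla(\ell T_w)=A_w^T\nabla\ell$. Call $\ell$ \emph{admissible} if $0\neq\nabla\ell\in\Q$. The quantity
\[
m(\ell)=\int(1+|\ell|)^{-2}\,d\mu
\]
is a smoothed version of the measure of the strip $\{|\ell|\le1\}$. A \emph{wave packet of frequency $K$} is a non-zero Schwartz function $g$ with $|g(t)|\le(1+|t|)^{-2}$ whose Fourier transform $\widehat g(\xi)=\int g(t)e^{-i\xi t}dt$ is supported in $[K-1,K+1]$. Our principal estimate is the following.

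\begin{prop}\label{key}
There is a number $\Gamma$, depending only on $\eta$ and $\kappa$, with the following property. Assume {\rm(S), (B), (C)} and {\rm(E)}, and let $0<\Delta\le1/6$. Then there are $K\ge2$ and $c>0$ such that, for every wave packet $g$ of frequency $K$ and all sufficiently large $R$, the directions of the gradients of the admissible $\ell$ satisfying
\begin{equation}\label{bad}
|\nabla\ell|=R,\qquad\Big|\int g(\ell(x))\,d\mu(x)\Big|>R^{-c}m(\ell)+R^{-\beta-\Delta}
\end{equation}
can be covered by at most $R^{\beta-\tau+\Gamma\Delta}$ arcs of length $2/R$. In particular there are no such $\ell$ if $\beta-\tau+\Gamma\Delta<0$.
\end{prop}

The proof occupies the next three subsections. In it, $C$ denotes constants that may depend on the IFS and on the constants in (S)--(E), but not on $\delta$, $g$ or $R$. We fix $\delta$, small in terms of these constants and $\Delta$, and put
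\[
W=W_\delta,\quad M=\delta^{-\kappa-1},\quad K=M^8,\quad\zeta=M^{-10},\quad c=\frac{\zeta\Delta}{12\log(1/\delta)}<\frac\Delta4 .
\]
We treat the words $a\in W$ as letters. By (E), as $\delta$ is small,
\begin{equation}\label{inverse}
\|\ell\|\le M\|\ell T_a\|\qquad(a\in W).
\end{equation}
Next $g$ is fixed, and finally $R$ is taken large.

\subsection{A majorant and a rigidity lemma}

Define
\[
G(\ell)=\int g(\ell(x))\,d\mu(x),\qquad F(\ell)=\max_u\frac{|G(\ell+u)|}{(1+\|u\|)^4},
\]
where $u$ ranges over all affine functions. The maximum exists and is positive because $G$ is bounded, continuous and not identically zero. The definitions give
\begin{equation}\label{slow}
\begin{gathered}
m(\ell+u)\le(1+\|u\|)^2m(\ell),\qquad F(\ell+u)\le(1+\|u\|)^4F(\ell),\\
|G(\ell)|\le F(\ell)\le m(\ell)\le1 .
\end{gathered}
\end{equation}
By \eqref{cut}, $G(\ell)=\sum_{a\in W}p_aG(\ell T_a)$ and $m(\ell)=\sum_{a\in W}p_am(\ell T_a)$.

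From now on $\varphi$ is a fixed real, even Schwartz function such that $\widehat\varphi$ has compact support and equals $1$ on $[-1,1]$.

\begin{lemma}\label{phase}
There are an absolute constant $C_1$, and a constant $C_g$ depending on $g$, such that for all $\ell$:
\begin{itemize}
\item[(i)] $|G(\ell+u)-e^{iKu(0)}G(\ell)|\le C_1(\|u\|+K|\nabla u|)F(\ell)$ if $\|u\|\le1/K$;
\item[(ii)] $|G(t\ell)-G(\ell)|+|F(t\ell)-F(\ell)|\le C_g|t-1|\,m(\ell)$ if $1/2\le t\le2$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $u\ne0$, let $b=\|u\|+K|\nabla u|\le2$, and let $U(t)=e^{-itKu(0)}G(\ell+tu)$. By Fourier inversion for $g$, the function $U$ is an absolutely convergent superposition of exponentials with frequencies $\xi u(x)-Ku(0)$, where $x\in D$ and $|\xi-K|\le1$. These frequencies lie in $[-b,b]$. Hence $U$ is unchanged by convolution with $b\varphi(b\,\cdot)$, and
\[
U'(t)=b\int U(t-y/b)\,\varphi'(y)\,dy .
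\]
Since $|U(t)|\le(1+b|t|)^4F(\ell)$ for all $t$, we get $|U'|\le C_1bF(\ell)$ on $[0,1]$.

(ii) On $D$, for $1/2\le t\le2$ and any $u$,
\[
\Big|\frac{\partial}{\partial t}g(t\ell+u)\Big|\le C_g'\frac{|\ell|}{(1+|t\ell+u|)^3}\le 8C_g'\frac{(1+\|u\|)^3}{(1+|\ell|)^2}.
\]
So $|G(t\ell+u)-G(\ell+u)|\le8C_g'|t-1|(1+\|u\|)^3m(\ell)$, which bounds both terms.
\end{proof}

For an affine function $h$ put
\[
S(h)=\sum_{a\in W}p_aF(hT_a),\qquad q_h(a)=\frac{p_aF(hT_a)}{S(h)}.
\]
Thus $|G(h)|\le S(h)$, and $q_h$ is a probability distribution on $W$. Let $C_2=4C_1+8$. We say that $h$ is \emph{aligned} if
\[
|G(h)|\ge(1-1/K)S(h)\quad\text{and}\quad S(h)\ge R^{-2c}m(h).
\]
We say that a non-constant $h$ is \emph{spread} if
\begin{itemize}
\item[(a)] $q_h\{a:x_a\in B\}\le1/4$ for every closed disc $B$ of radius $C_2\delta$, and
\item[(b)] $q_h\{a:x_a\text{ is further than $3\delta$ from the line }h=0\}\le1/4$.
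\end{itemize}
Tilting the line of a spread function changes the phases of the terms $G(hT_a)$ by different amounts. The next lemma shows that this destroys alignment.

\begin{lemma}\label{rigid}
Let $h$ be aligned and spread, and let $h'$ be aligned. Suppose that $th'=h+u$, where $|t-1|\le R^{-3c}$, $\|u\|\le1/K$ and $\nabla u\perp\nabla h$. Then $|\nabla u|\le C\delta^{-1}K^{-3/2}$.
\end{lemma}

\begin{proof}
By Lemma \ref{phase}(ii), replacing $h'$ by $th'$ changes $G$ and $S$ by at most $C_gR^{-3c}m(h')\le C_gR^{-c}S(h')$. So for large $R$, using \eqref{slow},
\[
|G(h+u)|\ge(1-2/K)S(h+u)\ge(1-C/K)S(h).
\]
Let $\omega$ and $\omega'$ be the arguments of $G(h)$ and $G(h+u)$, and put
\[
z_a=e^{-i\omega}\frac{G(hT_a)}{F(hT_a)},\qquad z_a'=e^{-i\omega'}\frac{G(hT_a+uT_a)}{F(hT_a)} .
\]
Both have modulus at most $1+C/K$, and their $q_h$-averages are real and at least $1-C/K$. Hence the averages of $|z_a-1|^2$ and $|z'_a-1|^2$ are at most $C/K$. By Chebyshev's inequality and (b), there is a set $V\subset W$ with $q_h(V)\ge1/2$ such that, for $a\in V$, both $z_a$ and $z_a'$ are within $CK^{-1/2}$ of $1$, and $x_a$ is within $3\delta$ of the line $h=0$. Applying Lemma \ref{phase}(i) to $hT_a$ and $uT_a$ gives
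\begin{equation}\label{phases}
\big|e^{iKu(x_a)}-e^{i(\omega'-\omega)}\big|\le CK^{-1/2}+C_1K\delta|\nabla u|\qquad(a\in V).
\end{equation}
By (a) there are $a,b\in V$ with $|x_a-x_b|>C_2\delta$. As $\nabla u$ is parallel to the line $h=0$,
\[
(C_2-6)K\delta|\nabla u|\le K|u(x_a)-u(x_b)|\le2 .
\]
Since $|e^{iy}-1|\ge|y|/2$ for $|y|\le2$, it follows from \eqref{phases} that
\[
(2C_1+1)K\delta|\nabla u|\le2CK^{-1/2}+2C_1K\delta|\nabla u|,
\]
which is the required bound.
\end{proof}

\subsection{A bad line gives many paths without cancellation}

Fix an admissible $\ell$ satisfying \eqref{bad}, and let
\[
J=\Big\lfloor\frac{(1-3\Delta)\log R}{\log(1/\delta)}\Big\rfloor .
\]
Since $\delta$ is small, we have $C^J\le R^\Delta$ for each of the constants $C$ that we meet. By \eqref{pos}, each letter multiplies the length of an admissible gradient by a factor between $\delta/C$ and $\delta$. Therefore
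\begin{equation}\label{grad}
|\nabla(\ell T_w)|\ge R^{2\Delta}\ \ (w\in W^j,\ j\le J),\qquad|\nabla(\ell T_w)|\le R^{3\Delta}/\delta\ \ (w\in W^J).
\end{equation}

Each path $a_1\cdots a_J\in W^J$ determines affine functions as follows. Let $\ell_0=\ell$. Given $\ell_j$, let $u_j$ attain the maximum defining $F(\ell_j)$, with a fixed rule for breaking ties, and put
\[
h_j=\ell_j+u_j,\qquad\ell_{j+1}=h_jT_{a_{j+1}} .
\]
We choose a path at random by drawing $a_{j+1}$ from the distribution $q_{h_j}$, and write $w_j=a_1\cdots a_j$. The \emph{loss} at step $j$ is
\begin{equation}\label{loss}
L_j=\log\frac{S(h_j)}{F(\ell_j)}=4\log(1+\|u_j\|)+\log\frac{S(h_j)}{|G(h_j)|},
\end{equation}
a sum of two non-negative terms. Let $Y_j=L_0+\cdots+L_{j-1}$. The product of the transition probabilities telescopes, so the probability of a given prefix is
\begin{equation}\label{tele}
\Prob(w_j)=p_{w_j}\frac{F(\ell_j)}{F(\ell)}\,e^{-Y_j}\le R^{\beta+\Delta}p_{w_j}.
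\end{equation}
From \eqref{loss},
\begin{equation}\label{drift}
1+\|\ell_j-\ell T_{w_j}\|\le e^{Y_j/4},\qquad1+\|h_j-\ell T_{w_j}\|\le e^{Y_{j+1}/4}.
\end{equation}
Thus $m(\ell_j)\le e^{Y_j/2}m(\ell T_{w_j})$. Combining this with the equality in \eqref{tele} and with $F(\ell)\ge R^{-c}m(\ell)$ gives
\begin{equation}\label{dom}
\Prob(w_j)\le R^c\cdot\frac{p_{w_j}m(\ell T_{w_j})}{m(\ell)}\cdot\frac{F(\ell_j)}{m(\ell_j)}\cdot e^{-Y_j/2}.
\end{equation}
Here the second factor sums to $1$ over $W^j$, and the last two are at most $1$.

Call step $j$ \emph{rigid} if $L_j\le\zeta$ and $h_j$ is spread. Call the path \emph{good} if at most $109\Delta J/\eta$ of the steps $0\le j<J$ fail to be rigid, and for all $0\le j\le J$
\begin{equation}\label{regular}
Y_j\le4c\log R,\qquad F(\ell_j)\ge R^{-2c}m(\ell_j),\qquad\ell T_{w_j}\text{ has a zero in }2D.
\end{equation}
At a rigid step of a good path, $\|u_j\|\le\zeta$ and $h_j$ is aligned. This follows from \eqref{loss} together with $S(h_j)\ge(1+\|u_j\|)^4F(\ell_j)\ge R^{-2c}m(h_j)$.

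\begin{lemma}\label{many}
The good paths $w\in W^J$ satisfy $\sum p_w\ge\frac12R^{-\beta-\Delta}$.
\end{lemma}

\begin{proof}
By \eqref{tele} it is enough to show that the path is good with probability at least $1/2$.

For given $j$, each of the first two conditions in \eqref{regular} fails with probability at most $R^{-c}$, by \eqref{dom}. If $\ell T_w$ has no zero in $2D$, then $|\ell|\ge R^{2\Delta}$ on $T_w(D)$ by \eqref{grad}. Summing over such $w\in W^j$ and using (S) on dyadic ranges of $|\ell|$,
\[
\sum p_wm(\ell T_w)\le\int_{|\ell|\ge R^{2\Delta}}|\ell|^{-2}d\mu\le CR^{-\beta-2\Delta}\le CR^{-\Delta}m(\ell).
\]
So the third condition also fails with probability at most $R^{-c}$. Let $\varepsilon_j$ be the $q_{h_j}$-measure of the set of $a$ for which $\ell T_{w_ja}$ has no zero in $2D$. We have just shown that $\Ex\varepsilon_j\le R^{-c}$. As $J=O(\log R)$, with probability $1-o(1)$ we have \eqref{regular} and $\varepsilon_j\le1/4$ for all $j$.

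On this event $Y_J\le4c\log R\le\zeta\Delta J$, so at most $\Delta J$ steps have $L_j>\zeta$. Moreover every $h_j$ satisfies (b). Indeed, if $\ell T_{w_ja}$ has a zero in $2D$, then $h_jT_a$ has a zero in $3D$ by \eqref{grad} and \eqref{drift}, so $x_a$ is within $3\delta$ of the line $h_j=0$.

It remains to deal with (a). Choose a closed disc $B$ of radius $C_2\delta$ that maximises $b_j=q_{h_j}\{a:x_a\in B\}$. Divide $W$ into three classes: the letters with $x_a\in B$, the other letters for which $\ell T_{w_ja}$ has a zero in $2D$, and the rest. By \eqref{cut} and (B), the first class has $\sum p_a\le C\delta^{\beta+\eta}$. For $a$ in the second class $T_a(D)$ is within $3\delta$ of the line $\ell T_{w_j}=0$, so this class has $\sum p_a\le C\delta^\beta$ by (S). The log-sum inequality gives
\[
\sum_{a\in W}q_{h_j}(a)\log\frac{q_{h_j}(a)}{p_a}\ge(\beta+\eta b_j-\varepsilon_j)\log\frac1\delta-C .
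\]
The expectations of the left-hand sides add up to $\Ex\log(\Prob(w_J)/p_{w_J})$, which is at most $(\beta+\Delta)\log R$ by \eqref{tele}. Hence
\[
\frac\eta J\sum_{j<J}\Ex b_j\le\frac{\beta+\Delta}{1-3\Delta}-\beta+\frac C{\log(1/\delta)}+o(1)\le9\Delta .
\]
The expected number of $j$ with $b_j>1/4$ is therefore at most $36\Delta J/\eta$. With probability at least $2/3$ there are at most $108\Delta J/\eta$ of them, and the lemma follows.
\end{proof}

\subsection{There are few paths without cancellation}

Let $\mathcal L$ be a maximal set of admissible functions satisfying \eqref{bad} whose gradients have $1/R$-separated directions. A \emph{good pair} is a function $\ell\in\mathcal L$ together with one of its good paths $w$. We bound the sum of $p_w$ over all good pairs by reconstructing the pairs backwards from level $J$.

The \emph{type} of a good pair consists of its set of non-rigid steps and the integers $n_j=\lfloor L_j\rfloor$. Since $\sum n_j\le Y_J\le J$, there are at most $2^J\binom{2J}J\le8^J$ types. Fix one of them. A \emph{$j$-cluster} is a non-empty set of good pairs of this type such that
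\begin{itemize}
\item they all have the same letters $a_{j+1},\dots,a_J$, and
\item each can be given a multiplier $t>0$, with $|\log t|\le(J-j)R^{-\Delta}$, so that the functions $t\ell_j$ form a set of diameter at most $\zeta$.
\end{itemize}
The \emph{weight} of the cluster is $p_{a_{j+1}}\cdots p_{a_J}$. For large $R$ all multipliers lie in $[1/2,2]$.

\begin{lemma}\label{split}
A $(j+1)$-cluster of weight $P$ can be partitioned into $j$-clusters whose total weight is at most $C\delta^\tau P$ if step $j$ is rigid, and at most $C\delta^\tau\zeta^{-3}e^{3n_j}P$ otherwise.
\end{lemma}

\begin{proof}
We first divide the cluster according to the letter $a=a_{j+1}$. By \eqref{grad}, \eqref{drift} and \eqref{regular}, the vectors $t\nabla(\ell T_{w_{j+1}})$ have length at least $R^{2\Delta}/2$ and lie within $5R^c$ of one another. So their directions lie in an arc of length $o(1)$, and this arc meets $\phi_a(\Q)$ for each letter $a$ that occurs. There are finitely many closed arcs $\phi_a(\Q)$, so by compactness any of them that meet a sufficiently short arc have a common point. By (C), the letters that occur have $\sum p_a\le C\delta^\tau$.

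Now consider the pairs with a given letter $a$. Since $th_jT_a=t\ell_{j+1}$, the functions $th_j$ form a set of diameter at most $M\zeta\le1$, by \eqref{inverse}. If step $j$ is not rigid we keep the multipliers. As $\|u_j\|\le e^{n_j+1}$, the functions $t\ell_j=th_j-tu_j$ can be divided into $C\zeta^{-3}e^{3n_j}$ sets of diameter at most $\zeta$, as required.

Suppose that step $j$ is rigid. Fix one pair, with multiplier $t_0$ and with $h_j=h$. Take any other, with multiplier $t$ and with $h_j=h'$ and $\ell_j=\ell_j'$. The function $d=th'-t_0h$ satisfies $\|dT_a\|\le\zeta$ and $\|d\|\le M\zeta$. Define a new multiplier $t'$ by requiring the gradient of
\[
u=t'h'-t_0h
\]
to be perpendicular to $\nabla h$. This means that
\[
\frac t{t'}=1+\frac{\langle\nabla d,\nabla h\rangle}{t_0|\nabla h|^2}.
\]
Since $|\nabla h|\ge R^{2\Delta}/2$, we get $|t'-t|\le CM\zeta/|\nabla h|$ and $|\log(t'/t)|\le R^{-\Delta}$.

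By \eqref{grad}, \eqref{drift} and \eqref{regular}, $h'T_a$ has a zero in $3D$. So $h'$ has a zero $y\in T_a(3D)\subset3D$. It follows that $\|h'\|\le4|\nabla h'|\le C|\nabla h|$, and hence
\[
\|u\|\le\|d\|+|t'-t|\,\|h'\|\le CM\zeta\le\frac1{2K}.
\]
Also $|t'/t_0-1|\le3JR^{-\Delta}\le R^{-3c}$. We may therefore apply Lemma \ref{rigid} to $(t'/t_0)h'=h+u/t_0$, obtaining $|\nabla u|\le C\delta^{-1}M^{-12}\le\zeta$. Moreover $|u(y)|=|d(y)|\le3\|dT_a\|\le3\zeta$, so $\|u\|\le7\zeta$. As $\|h'-\ell_j'\|\le\zeta$, every $t'\ell_j'$ lies within $9\zeta$ of the single function $t_0h$. These functions can be divided into an absolutely bounded number of sets of diameter at most $\zeta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Every good pair has $\|\ell_J\|\le4R^{3\Delta}/\delta$, by \eqref{grad}, \eqref{drift} and \eqref{regular}. So for large $R$ the pairs of a given type can be partitioned into at most $R^{10\Delta}$ $J$-clusters, each of weight $1$. We apply Lemma \ref{split} $J$ times. A $0$-cluster is a single pair: its members have the same path, and the directions of their gradients $\nabla\ell$ differ by at most $C\zeta/R<1/R$. Summing over types,
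\[
\sum_{\text{good pairs}}p_w\le8^JR^{10\Delta}(C\delta^\tau)^Je^{3J}\zeta^{-327\Delta J/\eta}.
\]
Here $(8Ce^3)^J\le R^\Delta$, $\delta^{\tau J}\le\delta^{-2}R^{-\tau+6\Delta}$ and $\zeta^{-J}\le R^{10(\kappa+1)}$. By Lemma \ref{many} the same sum is at least $\frac12R^{-\beta-\Delta}\#\mathcal L$. Thus $\#\mathcal L\le R^{\beta-\tau+\Gamma\Delta}$ for large $R$, with $\Gamma=19+3270(\kappa+1)/\eta$. The maximality of $\mathcal L$ gives the covering.
\end{proof}

\subsection{Densities and intervals}

For a unit vector $v$, let $\mu_v$ be the image of $\mu$ under $x\mapsto\langle v,x\rangle$.

\begin{prop}\label{dens}
In the setting of Proposition \ref{key}, let $\gamma=\beta-\tau+\Gamma\Delta$.
\begin{itemize}
\item[(i)] If $\beta+\Delta>1$, then $\mu_v$ has a H\"older continuous density for all unit vectors $v\in\Q$ outside a set of Hausdorff dimension at most $\max\{\gamma,0\}$.
\item[(ii)] If $\beta+\Delta>1$ and $\gamma<0$, then this holds for all unit vectors $v\in\Q$, and the density is H\"older continuous jointly in $(v,t)$.
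\item[(iii)] If $\beta+\Delta\le1$ and $\gamma<0$, then {\rm(S)} holds with every exponent less than $\beta+\Delta$.
\end{itemize}
\end{prop}

\begin{proof}
Let $f_n(v,t)=2^n\int\varphi(2^n(\langle v,x\rangle-t))\,d\mu(x)$ and $N_n(v)=\sup_t|f_n(v,t)|$. Then $f_n(v,\cdot)$ converges to $\mu_v$ as a distribution, and $f_n$ is Lipschitz in $(v,t)$ with constant $O(4^n)$.

Take a non-negative Schwartz function $\sigma$ with $\sigma(0)>0$ and with $\widehat\sigma$ supported in $[-1,1]$. The convolutions of $\sigma(2^n\cdot)$ with $\mu_v$ and with $f_n(v,\cdot)$ agree, so
\begin{equation}\label{interval}
\mu_v(I)=O(2^{-n}N_n(v))\quad\text{for all intervals $I$ of length }2^{-n}.
\end{equation}
Consequently $m(\ell)=O(2^{-n}N_n(v))$ whenever $\nabla\ell$ is parallel to $v$ and has length comparable to $2^n$.

The Fourier transform of $2\varphi(2t)-\varphi(t)$ has compact support not containing $0$. By a partition of unity, this function is a finite linear combination of functions $g_i(\xi_it)$, where $\xi_i\ne0$ and each $g_i$ is a wave packet of frequency $K$. Apply Proposition \ref{key} to each $g_i$ with $R=|\xi_i|2^n$. For large $n$ we obtain a set $X_n$ of directions, covered by $O(2^{\gamma n})$ arcs of length $2^{-n}$, such that for unit vectors $v\in\Q$ with direction outside $X_n$
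\begin{equation}\label{rec}
\sup_t|f_{n+1}(v,t)-f_n(v,t)|=O\big(2^{-cn}N_n(v)+2^{(1-\beta-\Delta)n}\big),
\end{equation}
uniformly in $v$.

The set $\limsup X_n$ has dimension at most $\max\{\gamma,0\}$. For any other direction \eqref{rec} holds for all large $n$. As $\sum2^{-cn}<\infty$, it follows that
\[
N_n(v)=O\Big(\sum_{j\le n}2^{(1-\beta-\Delta)j}\Big).
\]
If $\beta+\Delta>1$ then $N_n(v)$ is bounded, so by \eqref{rec} the functions $f_n(v,\cdot)$ converge uniformly at an exponential rate. In view of their Lipschitz constants the limit is H\"older continuous, which proves (i). If $\gamma<0$ then $X_n$ is empty for large $n$, and all these estimates are uniform in $v$. This gives (ii), and together with \eqref{interval} it gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The conclusions are unaffected by a linear change of coordinates. Let $E'$ be the attractor of the subsystem in Proposition \ref{sub}, and take $\Delta=2\varepsilon$. Then $\beta+\Delta>1$ and $\gamma=1-\tau_0+2\Gamma\varepsilon$, where $\Gamma$ does not depend on $\varepsilon$. The support of a probability measure with a continuous density contains an interval. So by Proposition \ref{dens}, the set $X(E')\cap\Q$ is empty if $\gamma<0$ and has dimension at most $\gamma$ otherwise.

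The powers of a positive matrix bring every direction but one into $\Q$, and the remaining direction is moved by some $\phi_i$. Hence for every $\theta$ there is a word $w$ with $\phi_w(\theta)\in\Q$. Since $T_w(E')\subset E$, \eqref{copy} gives
\[
X(E)\subset\bigcup_w\phi_w^{-1}\big(X(E')\cap\Q\big).
\]
If $\tau(\mu)>1$ then $\tau_0>1$, so $\gamma<0$ for small $\varepsilon$, proving (i). Otherwise $\tau_0=\tau(\mu)$, and letting $\varepsilon\to0$ proves (ii).
\end{proof}

For Theorem \ref{meas}, and again in the appendix, we need to deduce (B) from (S).

\begin{lemma}\label{ball}
Suppose that a strongly separated positive IFS satisfies {\rm(S)}, {\rm(E)} and $p_w\le C\|A_w\|^s$ for all $w$, where $1<s\le2$. Then {\rm(B)} holds with $\eta=(s-1)/\kappa$.
\end{lemma}

\begin{proof}
Let $B=B(x,\delta)$. As $\mu$ has no atoms, we may assume that $E\cap B$ contains two points. Let $w$ be the longest word with $E\cap B\subset T_w(E)$. Then $B$ meets two of the sets $T_{wi}(E)$, so $\alpha_2(A_w)\le C\delta$, and $\|A_w\|\le C\delta^{1/\kappa}$ by (E). By \eqref{pos}, $T_w^{-1}B$ lies in a strip of width $C\delta/\|A_w\|$ with normal in $\Q$. Therefore
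\[
\mu(B)=p_w\mu(T_w^{-1}B)\le C\|A_w\|^{s-\beta}\delta^\beta\le C\delta^{\beta+(s-1)/\kappa}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{meas}]
We may assume $s\le2$. Condition (E) holds for some $\kappa$ because the $A_i$ are invertible contractions. A direction lies in at most two arcs $\phi_w(\Q)$ of each generation, and the words of $W_\delta$ have length $O(1+\log(1/\delta))$. So (C) holds for any fixed $1<\tau<s$. Let $\eta$ be as in Lemma \ref{ball}, and choose $0<\Delta\le1/6$ with $\Gamma\Delta<\tau-1$.

Let $\beta_*$ be the supremum of the exponents in $[0,1]$ for which (S) holds; it holds trivially with exponent $0$. Choose such an exponent $\beta$ with $\beta+\Delta>\beta_*$. Then (B) holds and $\gamma<0$. If $\beta+\Delta\le1$, Proposition \ref{dens}(iii) contradicts the definition of $\beta_*$. So $\beta+\Delta>1$, and Proposition \ref{dens}(ii) applies.
\end{proof}

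\begin{proof}[Proof of Corollary \ref{curves}]
We work with the subsystem used for Theorem \ref{main}(i), and construct a recurrent compact set of lines in the sense of \cite{MY}. For admissible $\ell$, let $f(\ell)$ be the density at $0$ of the image of the measure under $\ell/|\nabla\ell|$. This is a uniformly continuous function of $\ell/|\nabla\ell|$, and by \eqref{cut}
\[
f(\ell)=\sum_{a\in W_\delta}p_a\frac{|\nabla\ell|}{|\nabla(\ell T_a)|}f(\ell T_a).
\]
Only those $a$ for which $T_a(D)$ meets the line $\ell=0$ contribute. They have $\sum p_a\le4\delta(f(\ell)+o(1))$, uniformly as $\delta\to0$. Hence $f(\ell)\le C_3(f(\ell)+o(1))\max_af(\ell T_a)$, with $C_3\ge1$ independent of $\delta$. Let $b=1/(4C_3)$. We can then fix $\delta$ so that
\begin{equation}\label{recur}
f(\ell)\ge b\quad\Longrightarrow\quad f(\ell T_a)\ge2b\ \text{ for some }a\in W_\delta .
\end{equation}

Let $x_0$ be the fixed point of one map $T$ of the subsystem, and let $v_0$ be the dominant eigenvector of its matrix. Given $\varepsilon>0$, we may replace $\Phi$ by a multiple of $\Phi\circ T^n$ with $n$ large, and so assume that on $D$ the gradient $\nabla\Phi$ lies in $\Q$ and is within $\varepsilon$ of a fixed unit vector. For $t\in\R$, let $\ell_w$ be the affine approximation to $\Phi\circ T_w-t$ at $0$. Its error on $D$ is at most $2\varepsilon\|A_w\|$, so for $a\in W_\delta$
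\[
\|\ell_{wa}-\ell_wT_a\|\le4\varepsilon\|A_w\|\le C\varepsilon\delta^{-1}|\nabla\ell_{wa}| .
\]
For small $\varepsilon$, \eqref{recur} now shows that $f(\ell_w)\ge b$ implies $f(\ell_{wa})\ge b$ for some $a$. A continuous probability density supported in $[-1,1]$ exceeds $1/4$ on an interval, so $f(\ell_\emptyset)\ge b$ for an interval of $t$. For each such $t$ we obtain nested sets $T_w(D)$, shrinking to a point of $E$, on which $|\Phi-t|\le C\|A_w\|$. At this point $\Phi=t$. For the distance sets take $\Phi(x)=|x-y|^2$ in the original coordinates.
\end{proof}

\section{Appendix: Technical Proofs}

\subsection{Positive subsystems}

The following lemma is a planar form of an argument of Abels, Margulis and Soifer \cite{AMS}. Positive and strongly separated subsystems are used for related purposes in \cite{MS,BKK}.

\begin{lemma}\label{positive}
For a SIP system there are a linear change of coordinates, a number $c_1>0$ and a finite set $\mathcal Y$ of words with the following properties.
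\begin{itemize}
\item[(i)] For every word $w$ there are $y,y'\in\mathcal Y$ such that the entries of $A_{ywy'}$ all have the same sign and have modulus at least $c_1\|A_w\|$.
\item[(ii)] Any positive subsystem with at least three maps can be made SIP by replacing at most two of its words $a$ by words $ay$, where $y\in\mathcal Y$ and $\pm A_y$ is positive.
\end{itemize}
\end{lemma}

\begin{proof}
Let $A_z$ have eigenvalues of different moduli, with dominant eigendirection $\theta^+$ and other eigendirection $\theta^-$. Suitable multiples of $A_z^n$ converge to the projection $P$ onto $\theta^+$ along $\theta^-$. Choose coordinates in which all the entries of $P$ equal $1/2$. For any matrix $A$, the product $PAP$ is a multiple of $P$. If it is non-zero, then $\pm A_z^nAA_z^n$ is positive for large $n$.

(i) For each matrix $A\neq0$, irreducibility gives words $r,r'$ with $PA_rAA_{r'}P\ne0$. So $\pm A_yAA_{y'}$ is positive for some $y,y'$. This is an open condition on $A$, and compactness of $\{\|A\|=1\}$ gives (i).

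(ii) By strong irreducibility there are words $r,r'$ such that neither $A_r\theta^+$ nor $A_{r'}^{-1}\theta^-$ lies in $\{\theta^+,\theta^-\}$. For large $n$ the words $z^n$, $z^nrz^n$ and $z^nr'z^n$ have positive matrices, up to sign. These have no common eigendirection, since the second moves $\theta^+$ and the third moves $\theta^-$. Include them in $\mathcal Y$. Now let $a_1,a_2,a_3$ be words of the subsystem, and let $\theta_1,\theta_2$ be the eigendirections of $A_{a_3}$. For $i=1,2$, if $A_{a_i}$ fixes $\theta_i$, append to $a_i$ one of the three words above that moves $\theta_i$. The resulting positive system has no common eigenvector.
\end{proof}

We scale the new coordinates so that $E\subset\frac12D$. Then $T_w$ is a contraction with $T_w(D)\subset D$ for all sufficiently long words $w$, and only such words are used in our subsystems.

\subsection{Proof of Proposition \ref{sub}}

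We use the coordinates of Lemma \ref{positive}; this does not affect the Lyapunov exponents or the dimensions of $\mu$ and $\mu_F$. We first find a separated subsystem with control on the cones, and then remove the words that lie in heavy strips.

\begin{lemma}\label{first}
Let $\kappa=2+2\chi_2/\chi_1$. For every small $\varepsilon>0$ there are $0<\lambda<1$ and a strongly separated positive SIP subsystem, with alphabet $\Lambda_1$ and equal probabilities $q_a$, such that for all $n\ge1$, $w\in\Lambda_1^n$, unit vectors $v\in\Q$ and directions $\theta$,
\begin{gather}
\lambda^{(1+\varepsilon)n}\le|A_w^Tv|\le\|A_w\|\le\lambda^{(1-\varepsilon)n},\label{sizes}\\
\alpha_2(A_w)\ge\|A_w\|^\kappa,\qquad q_w\le\|A_w\|^s,\label{weights}\\
\sum\{q_w:w\in\Lambda_1^n,\ \theta\in\phi_w(\Q)\}\le\lambda^{(\tau_0-\varepsilon)n}.\label{conemass}
\end{gather}
\end{lemma}

\begin{proof}
Fix $s<s'<s''<\dim_H\mu$, and assume that $\varepsilon<1/2$ and $s(1+\varepsilon)<s'$. Take $d<\dim_H\mu_F$ close to $\dim_H\mu_F$, take $\varepsilon'>0$ small, and let $l$ be a large integer. Put
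\[
\lambda=e^{-\chi_1l},\qquad r=e^{-(\chi_1-2\varepsilon')l},\qquad\varrho=e^{-(\chi_2-\chi_1-3\varepsilon')l}.
\]
We choose $d$ and $\varepsilon'$ so that $r^{s''}=o(\lambda^{s'})$ and $\varrho^d=o(\lambda^{\tau_0-\varepsilon/2})$ as $l\to\infty$.

Draw $w\in\Lambda^l$ with probability $p_w$. Call $w$ \emph{typical} if $|\frac1l\log\alpha_j(A_w)+\chi_j|\le\varepsilon'$ for $j=1,2$, an event of probability $1-o(1)$. Let $\theta_w$ be the direction of the major axis of $A_w^T(D)$. For typical $w$ we have $T_w(E)\subset B(x_w,r)$. Also, for any fixed $b>0$ and large $l$,
\begin{equation}\label{attract}
|A_w^Tv|\ge b\|A_w\||v|>0\quad\Longrightarrow\quad A_w^Tv\text{ has direction in }B(\theta_w,\varrho),
\end{equation}
because the component of $A_w^Tv$ perpendicular to $\theta_w$ has length at most $\alpha_2(A_w)|v|$. As $\mu_F$ has no atoms, for small $b$ the hypothesis of \eqref{attract} holds on a set of directions of $\mu_F$-measure at least $1/2$. Writing $U_r$ for the $r$-neighbourhood of $U$, we deduce from \eqref{cut} and $\mu_F=\sum p_w\phi_w\mu_F$ that
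\begin{equation}\label{transfer}
\Prob(w\text{ typical},\,x_w\in U)\le\mu(U_r),\qquad\Prob(w\text{ typical},\,\theta_w\in V)\le2\mu_F(V_\varrho).
\end{equation}
Apply this to $U=\{x:\mu(B(x,4r))>r^{s''}\}$ and $V=\{\theta:\mu_F(B(\theta,3\varrho))>\varrho^d\}$. By the choice of $s''$ and $d$, both right-hand sides tend to $0$. Hence there is a set $\mathcal G$ of typical words, with probability bounded below independently of $l$, that all satisfy $x_w\notin U$ and $\theta_w\notin V$ and all use the same pair $(y,y')$ in Lemma \ref{positive}(i).

Draw $N=\lceil\lambda^{-s'}\rceil$ words independently from the distribution conditioned on $\mathcal G$. For $w\in\mathcal G$ and such a random word $w'$, \eqref{transfer} shows that $|x_{w'}-x_w|\le3r$ has probability $O(r^{s''})$, and that $\theta_{w'}\in B(\theta_w,2\varrho)$ has probability $O(\varrho^d)$. Discard a drawn word $w$ if the first relation holds for some other draw, or if the second holds for more than $N\lambda^{\tau_0-\varepsilon/2}$ other draws. By Markov's inequality the expected number discarded is $o(N)$, so there is an outcome in which at least $N/2$ words remain. Let $\Lambda_1$ consist of the corresponding words $ywy'$, modified as in Lemma \ref{positive}(ii).

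The sets $T_w(E)$ for the remaining words are disjoint, so the subsystem is strongly separated. For $\varepsilon'$ small and $l$ large, each letter $a$ satisfies \eqref{sizes} with $n=1$, as well as $\alpha_2(A_a)\ge\lambda^{\kappa/2}$ and $q_a\le2\lambda^{s'}\le\lambda^{s(1+\varepsilon)}$. These bounds multiply along words, giving \eqref{sizes} and \eqref{weights}.

By Lemma \ref{positive}(i), \eqref{attract} applies to every non-zero vector of $A_y^T\Q$, so $\phi_{ywy'}(\Q)\subset\phi_{y'}(B(\theta_w,\varrho))$. Allowing for the two modified letters, a direction therefore lies in at most $3+N\lambda^{\tau_0-\varepsilon/2}$ of the arcs $\phi_a(\Q)$. Since $N\lambda^{\tau_0}\ge1$, this gives \eqref{conemass} for $n=1$. The general case follows by induction, because $\theta\in\phi_{wa}(\Q)$ implies $\theta\in\phi_a(\Q)$ and $\phi_a^{-1}(\theta)\in\phi_w(\Q)$.
\end{proof}

The second step passes from typical directions to all directions in $\Q$. As in the local entropy arguments of \cite{HSh,FK}, the point is that the initial direction is soon forgotten.

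\begin{proof}[Proof of Proposition \ref{sub}]
Let $\nu$ be the Bernoulli measure of Lemma \ref{first}, and let $\nu_F$ be its Furstenberg measure, which is supported in $\Q$. By \eqref{weights} the entropy exceeds the first Lyapunov exponent, so $\dim_H\pi_\theta\nu=1$ for $\nu_F$-almost every $\theta$, by Theorem \ref{known}.

Let $n$ be large and $r=\lambda^{(1-\varepsilon)n}$. For $w\in\Lambda_1^n$, call $(\theta,w)$ \emph{light} if
\[
\pi_\theta\nu\big(B(\pi_\theta x_w,7r)\big)\le r^{1-\varepsilon}.
\]
If $(\theta,w)$ is not light, then $\pi_\theta\nu(B(\pi_\theta x,8r))>r^{1-\varepsilon}$ for all $x\in T_w(D)$. So when $\theta$ and $w$ are drawn independently from $\nu_F$ and $q$, the pair is light with probability tending to $1$ as $n\to\infty$.

There is an integer $j_0\ge1$ such that, for all $n$, the arc $\phi_w(\Q)$ has length at most $r$ whenever $w$ has at least $j_0n$ letters. Fix an integer $N\ge j_0/\varepsilon$. Draw $\theta_0$ and $w_1,\dots,w_N\in\Lambda_1^n$ independently, and let $\theta_j=\phi_{w_j}(\theta_{j-1})$. Each $\theta_j$ has law $\nu_F$ and is independent of $w_{j+1}$. For large $n$ we can therefore fix $\theta_0\in\Q$ so that
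\[
\Lambda_2=\{w_1\cdots w_N:(\theta_j,w_{j+1})\text{ is light for all }0\le j<N\}
\]
has $q$-measure at least $1/2$. Our subsystem has alphabet $\Lambda_2$ and probabilities $q_a/q(\Lambda_2)\le2q_a$. Write $\lambda_2=\lambda^{nN}$.

To verify (S), let $L$ be any line with normal in $\Q$, and consider the words $w_1\cdots w_N\in\Lambda_2$ for which $T_{w_1\cdots w_N}(2D)$ meets $L$. Fix $w_1,\dots,w_j$, where $j_0\le j<N$. The line $T_{w_1\cdots w_j}^{-1}L$ has normal direction within $r$ of $\theta_j$, and passes within $2r$ of $x_w$ for every possible next block $w$. So any two possible blocks $w,w'$ satisfy $|\pi_{\theta_j}(x_w-x_{w'})|\le6r$, and $\pi_{\theta_j}T_{w'}(D)\subset B(\pi_{\theta_j}x_w,7r)$. Since $(\theta_j,w)$ is light, the possible blocks have total $q$-measure at most $r^{1-\varepsilon}$. It follows that, for large $n$, the letters $a\in\Lambda_2$ with $T_a(2D)\cap L\ne\emptyset$ have total probability at most
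\[
2r^{(1-\varepsilon)(N-j_0)}\le\lambda_2^{1-4\varepsilon}.
\]
Applying this to the lines $T_a^{-1}L$ and iterating, the words $w\in\Lambda_2^j$ with $T_w(2D)\cap L\ne\emptyset$ have total probability at most $\lambda_2^{(1-4\varepsilon)j}$. By \eqref{sizes}, these include all $w$ for which $T_w(D)$ comes within $\lambda_2^{(1+\varepsilon)j}$ of $L$. Thus (S) holds with $\beta=1-5\varepsilon$.

By \eqref{sizes}, a word over $\Lambda_2$ of norm at most $\delta$ has length $j$ with $\lambda_2^{(1+\varepsilon)j}\le\delta$. By \eqref{conemass}, the words of length $j$ whose arcs contain a given direction have total probability at most $(2\lambda_2^{\tau_0-\varepsilon})^j\le\lambda_2^{(\tau_0-2\varepsilon)j}$. Summing over $j$, and using $\tau_0\le2$, gives (C) with $\tau=\tau_0-5\varepsilon$.

Condition (E) is part of \eqref{weights}. Finally, for large $n$ a word $w\in\Lambda_2^j$ has probability at most $2^j\|A_w\|^s\le\|A_w\|^{(1+s)/2}$, and the subsystem is strongly separated. So Lemma \ref{ball} gives (B) with $\eta=(s-1)/(2\kappa)$. Neither $\eta$ nor $\kappa$ depends on $\varepsilon$, and replacing $\varepsilon$ by $\varepsilon/5$ completes the proof.
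\end{proof}

\end{document}
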